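\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\Mad}{\mathbf{Mad}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf Multiplicatively badly approximable pairs with a prescribed coordinate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Littlewood's conjecture concerns small values of $q\|q\alpha\|\|q\beta\|$. When $\alpha$ is given in advance, existing methods find $\beta$ for which this product stays above a constant multiple of $1/(\log q\log\log q)$, whereas the critical order is expected to be $1/\log q$. We determine exactly which $\alpha$ allow the critical order. The set of $\beta$ with $\liminf q\log q\,\|q\alpha\|\|q\beta\|>0$ has Hausdorff dimension one if $\liminf q\log q\,\|q\alpha\|>0$, and it is empty otherwise. The first case includes every badly approximable number, as well as $e$. The number $\beta$ can be taken badly approximable and can serve countably many $\alpha$ at once. The same dichotomy holds for all larger weights of logarithmic type. The proof rests on a repeated averaging argument that transfers a spectral gap from a space of lattices to a Cantor set on a single line.
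\end{abstract}

\section{Introduction}\label{sec:intro}

Products of distances to the nearest integer measure how well two real numbers can be approximated with a common denominator. Writing $\|x\|$ for the distance from $x$ to $\Z$, Littlewood's conjecture asserts that $\liminf_{q\to\infty}q\|q\alpha\|\|q\beta\|=0$ for all real $\alpha$ and $\beta$. Its possible exceptions form a set of Hausdorff dimension zero \citep{EKL}. To describe how slowly the product can decay, one inserts a weight $\psi$ and considers
\begin{align*}
\Mad(\psi)&=\{(\alpha,\beta):\ \liminf_{q\to\infty}q\,\psi(q)\|q\alpha\|\|q\beta\|>0\},\\
\Bad(\psi)&=\{\alpha:\ \liminf_{q\to\infty}q\,\psi(q)\|q\alpha\|>0\}.
\end{align*}
The set $\Bad=\Bad(1)$ consists of the badly approximable numbers. The set $\Mad(\log^2)$ is Lebesgue null \citep{Gallagher}, and \citet{BV} conjectured that $\log q$ is the critical weight, the smallest power of the logarithm for which $\Mad(\psi)$ is nonempty.

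Much of the work on this problem fixes $\alpha$ and lets only $\beta$ vary. For every $\alpha\in\Bad$, \citet{PV} found a set of badly approximable $\beta$ of dimension one for which $\liminf q\log q\,\|q\alpha\|\|q\beta\|$ is finite. We study the opposite question: for which $\alpha$ can this lower limit be made positive?

Lower bounds with fixed $\alpha$ have been obtained in three ways. The first uses the dyadic sieve of \citet{PS}, with which \citet{Mosh} and \citet{BM} reached the weight $\log^2q$ for $\alpha\in\Bad$. The second combines the Cantor sets of \citet{BV} with the geometry of rational points and lines. In this way \citet[Theorem~2]{Badziahin} reached $\log q\log\log q$, again for $\alpha\in\Bad$. The third uses a multiplicative Dani correspondence. It allowed \citet{FK} to treat higher dimensions and to relax the hypothesis to $\alpha\in\Bad(\log\log)$, but the weight remains $\log q\log\log q$. None of these methods yields a single $\beta$ at the critical weight, even when $\alpha$ is the golden ratio.

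We answer the question for every real $\alpha$. Logarithms are to base $2$ throughout. A nondecreasing function $\psi:[1,\infty)\to[1,\infty)$ is called \emph{admissible} if, for some constant $D$,
\[
\psi(q)\ge\log q\quad\text{and}\quad\psi(q^2)\le D\psi(q)\qquad(q\ge1).
\]
The main examples are $\max(1,\log q)^\lambda$ with $\lambda\ge1$.

\begin{theorem}\label{thm:main}
Suppose $\psi$ is admissible and $\mathcal A\subset\Bad(\psi)$ is finite or countable. Then
\[
\{\beta\in\Bad:\ (\alpha,\beta)\in\Mad(\psi)\text{ for every }\alpha\in\mathcal A\}
\]
has Hausdorff dimension one. If $\alpha\notin\Bad(\psi)$, then no $\beta$ satisfies $(\alpha,\beta)\in\Mad(\psi)$.
\end{theorem}

The factor $\log\log q$ in earlier work pays for the possibility that the intervals removed at one stage of a Cantor construction concentrate on the survivors of the preceding stages. We exclude this by means of a spectral gap. The difficulty is that a spectral gap describes random lattices, while a fixed $\alpha$ confines us to a null set of lattices. We therefore average repeatedly, over rapidly increasing lengths, until the remaining error is small enough to survive a crude comparison between this null set and Haar measure. The comparison is made using the Gauss reduction of two-dimensional lattices.

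Section~\ref{sec:review} collects the known tools. Section~\ref{sec:method} states the new estimates and explains how they fit together. Section~\ref{sec:comp} compares the outcome with earlier results, and Section~\ref{sec:final} mentions what is left open. All proofs are in the supplementary material at the end.

\section{Review of the dyadic sieve and of mixing}\label{sec:review}

We write $|\cdot|$ for the Euclidean norm of a vector, the operator norm of a matrix, and the Lebesgue measure of a set. Dyadic intervals are closed subintervals of $[0,1]$, and all functions are Borel. We fix
\[
\eta=10^{-8},\qquad 0<\theta\le\eta^2 .
\]
Constants implied by $\ll$ are absolute in this section and in Section~\ref{sec:avg}.

A \emph{$\theta$-sieve} is a sequence $[0,1]=S_0\supset S_1\supset\dots\supset S_{n-1}$ in which $S_j$ is a union of dyadic intervals of length $2^{-j}$ and $|S_j|\ge2^{-\theta}|S_{j-1}|$. Let $\nu_j$ be normalized Lebesgue measure on $S_j$. For $i\le j$ and $\Phi\ge0$, the definition gives
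\begin{equation}\label{eq:sieve}
\int\Phi\,d\nu_j\le2^{\theta(j-i)}\int\Phi\,d\nu_i\le2^{\theta(j-i)}\max_{|I|=2^{-i}}\frac1{|I|}\int_I\Phi(\beta)\,d\beta,
\end{equation}
where $I$ runs over dyadic intervals. This is the basic inequality of \citet{PS}. Suppose the set to be removed at stage $n$ is only known to occupy a proportion $c$ of each interval of length $n2^{-n}$. Then \eqref{eq:sieve} bounds its $\nu_{n-1}$-measure by about $cn^\theta$. To continue the sieve with this bound, one needs $\theta$ and $c$ of order at most $1/\log n$, which accounts for the factor $\log\log q$.

We use two spaces of lattices. Write vectors of $\R^3$ as $(w,v)$ with $w\in\R$ and $v\in\R^2$, and let $E_{ij}$ be the matrix units. Let $H\subset\SL_3(\R)$ be the copy of $\SL_2(\R)$ acting on $v$. It contains
\[
u(s)=I_3+sE_{23},\qquad h_t=\diag(1,2^{t/2},2^{-t/2}).
\]
Let $W$ be the group of maps $(w,v)\mapsto(w+zv,v)$, where $z$ is a row vector. The Lie algebras of $\SL_3(\R)$, $H$ and $W$ are denoted by $\fg$, $\fh$ and $\fw$.

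The first space is $X=\SL_3(\R)/\SL_3(\Z)$, the space of unimodular lattices in $\R^3$. The second is the orbit $Y=HW\Z^3$, whose points are the lattices
\[
[g,\xi]=\{(p+\xi k,\,gk):\ p\in\Z,\ k\in\Z^2\},
\]
with $g\in\SL_2(\R)$ and $\xi$ a row vector. The pairs representing $[g,\xi]$ are exactly $(g\gamma,(\xi+l)\gamma)$ with $\gamma\in\SL_2(\Z)$ and $l\in\Z^2$. On either space, $m$ denotes the invariant probability measure. On $Y$ it is induced by $dg\,d\xi$, so that $g\Z^2$ is a Haar random planar lattice and $\xi$ is uniform modulo $\Z^2$. We also use the formula of \citet{Siegel}: for $\varphi\ge0$ on $\R^2$ or $\R^3$, the sum of $\varphi$ over the nonzero points of a Haar random unimodular lattice has mean $\int\varphi$.

For a function $f$ on $X$ or $Y$ and a subspace $\fs$ of the Lie algebra acting there, put
\[
[f]_\fs=\sup_{x,\ 0\ne Z\in\fs}\frac{|f(\exp(Z)x)-f(x)|}{|Z|}.
\]
Lemma~\ref{lem:mix} is a standard form of the spectral gap. It requires smoothness along $H$ only, which is essential for us.

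\begin{lemma}\label{lem:mix}
Suppose $f$ and $f'$ are bounded real functions on $X$, or on $Y$, and $g\in H$. Then
\[
\Big|\int f(gx)f'(x)\,dm-\int f\,dm\int f'\,dm\Big|\ll|g|^{-1/2}(\sup|f|+[f]_\fh)(\sup|f'|+[f']_\fh).
\]
\end{lemma}

Let $V(\sigma,\beta)=I_3+\sigma E_{21}+\beta E_{23}$ and $b_\tau=\diag(2^{-\tau/2},2^\tau,2^{-\tau/2})$. The lattices $V(\sigma,\beta)\Z^3$ form a two-dimensional torus. Lemma~\ref{lem:torus} is a one-sided version of the equidistribution of its expanding translates, proved by the thickening argument of \citet{KM}.

\begin{lemma}\label{lem:torus}
Suppose $F:X\to[0,1]$ and $\tau\ge0$. Then
\[
\int_{[0,1]^2}F(b_\tau V(\sigma,\beta)\Z^3)\,d\sigma\,d\beta\ll\int F\,dm+2^{-\tau/25}(1+[F]_\fg).
\]
\end{lemma}

\section{Construction methodology}\label{sec:method}

\subsection{Repeated averaging}\label{sec:avg}

Define
\[
A_Rf(x)=\frac1{2R}\int_{-R}^Rf(u(s)x)\,ds .
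\]
Averages of this kind were used by \citet{Venkatesh} to apply a spectral gap to singular measures. In a sieve, \eqref{eq:sieve} lets us replace $f$ by $A_Rf$ at a cost of about $R^\theta$. The deviation of $A_Rf$ from its mean is small in Haar measure, but it might still be large on the survivors. We therefore treat the deviation as a new function and average it over a much greater length. At every step the gain from the spectral gap exceeds the cost of the next step. Theorem~\ref{thm:avg} records the result.

\begin{theorem}\label{thm:avg}
There is an absolute $\mu_0>0$ with the following property. Let $M$ be $X$ or $Y$, and let $x:\R\to M$ satisfy
\begin{equation}\label{eq:equiv}
x(\beta+2^{-n}s)=u(s)x(\beta)\qquad(\beta,s\in\R).
\end{equation}
Suppose $0<\mu\le\mu_0$, and $f:M\to[0,1]$ has $[f]_\fh\le8$ and $\int f\,dm\le\mu$. Suppose $T$ is real, $\ell$ is an integer, and $2\mu^{-5}\le T\le2^\ell\le2^n$. Then there are a power of two $R=2^L$ with $T^{1/1200}<R\le T$ and a function $F:M\to[0,1]$ such that:
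\begin{enumerate}
\item[(a)] $\int F\,dm\le R^{-1/5}$;
\item[(b)] $[F]_\fs\le R^3[f]_\fs$ if $\fs$ is normalized by all $u(s)$, and $[F]_\fs\le[f]_\fs$ if $\fs$ is centralized by all $u(s)$;
\item[(c)] $[F\circ h_L]_\fh\ll R^{1/400}$;
\item[(d)] for every $\theta$-sieve $S_0,\dots,S_{n-1}$,
\[
\int f(x(\beta))\,d\nu_{n-1}\ll\mu^{1/2}+n2^{\theta\ell}\max_{|I|=2^{\ell-n}}\frac1{|I|}\int_IF(x(\beta))\,d\beta .
\]
\end{enumerate}
\end{theorem}

\subsection{Lattices with a fixed first coordinate}

Fix an admissible $\psi$ and $\alpha\in\Bad(\psi)$. Since $\alpha$ is irrational, there is $a\in(0,1]$ with
\begin{equation}\label{eq:alpha}
\|q\alpha\|\ge\frac a{q\psi(q)}\qquad(q\ge1).
\end{equation}
From now on, implied constants may depend on $\alpha$ and $\psi$, and on nothing else. Put $\Psi=\psi(2^n)$. Admissibility gives $n\le\Psi\le n^{O(1)}$ for $n\ge2$.

To use Theorem~\ref{thm:avg}(d), we must bound the mean of $F$ along a curve in terms of its Haar integral. Because of (a), a loss of a small power of $R$ is acceptable. The first curve lies in $Y$ and is given by
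\[
y_N(\beta)=[h_Nu(\beta),(0,\alpha)].
\]
Its effective equidistribution is due to \citet{Strom}. We need only an upper bound, but we need it for functions that vary along $W$ on scales close to $2^{-N/2}$.

\begin{theorem}\label{thm:Y}
Suppose $n$ is large, $n/2\le N\le n$, $2^{-n}\le\rho\le1/10$, and $F:Y\to[0,1]$. Then
\[
\int_0^1F(y_N(\beta))\,d\beta\ll\rho(1+[F]_\fh)+2^{-N/2}[F]_\fw+\Psi^2\rho^{-7}\int F\,dm .
\]
\end{theorem}

The second family of curves lies in $X$ and is given by
\[
x_\tau(\beta)=\diag(2^{n-2\tau},2^\tau,2^{\tau-n})\,(I_3+\alpha E_{13}+\beta E_{23})\,\Z^3 .
\]
Expanding translates of planar lines in $X$ were applied to multiplicative approximation by \citet{CY}. Theorem~\ref{thm:X} gives the bound that we need on short intervals. In it, $\fe=\R E_{21}$, a subspace centralized by all $u(s)$.

\begin{theorem}\label{thm:X}
Suppose $1\le\tau\le(1/3+\eta)n$, $\ell=\min(n,3\tau)$, $I$ is an interval of length $2^{\ell-n}$, $0<\rho\le1$, and $F:X\to[0,1]$. Then
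\[
\frac1{|I|}\int_IF(x_\tau(\beta))\,d\beta\ll\rho[F]_\fe+\frac{\Psi\,2^{9\eta\tau}}\rho\Big\{\int F\,dm+\Psi\,2^{-\tau/25}(1+[F]_\fg)\Big\}.
\]
\end{theorem}

Both $y_n$ and $x_\tau$ satisfy \eqref{eq:equiv}.

\subsection{Construction of the second coordinate}

For $0<c<1$, put $\eps=c/\Psi$ and
\begin{align*}
\mathcal Q_n&=\{q\ge1:\ q^2\|q\alpha\|\le\eps2^n\},\\
B_n&=\{\beta\in[0,1]:\ \|q\beta\|\le2q2^{-n}\text{ for some }q\in\mathcal Q_n\}.
\end{align*}
Each $\mathcal Q_n$ is finite by \eqref{eq:alpha}. At stage $n$ we delete every dyadic interval of length $2^{-n}$ that contains a point with $\|q\beta\|\le q2^{-n}$ for some $q\in\mathcal Q_n$. These intervals lie in $B_n$. Theorem~\ref{thm:step} shows that they form a small part of the survivors, with $c$ independent of $n$.

\begin{theorem}\label{thm:step}
For every $\delta>0$ there are $c>0$ and $n_0$ such that $\nu_{n-1}(B_n)\le\delta$ for all $n\ge n_0$ and all $\theta$-sieves $S_0,\dots,S_{n-1}$.
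\end{theorem}

The proof divides $\mathcal Q_n$ into three ranges. Denominators up to $2^{(2/3-\eta)n}$ are treated together in $Y$. Those within a fixed power of $\Psi$ of $2^n$ are few enough for \eqref{eq:sieve} alone. The others are grouped into blocks and treated in $X$.

Theorem~\ref{thm:step} makes no assumption about which intervals were deleted earlier. We may therefore run the construction for countably many $\alpha$ together, and delete in addition any sufficiently small covering family. This gives Theorem~\ref{thm:main}.

\section{Comparison with earlier results}\label{sec:comp}

Table~\ref{tab} lists conditions under which $\{\beta:(\alpha,\beta)\in\Mad(\psi)\}$ has dimension one. The last row has both the smallest weight and the weakest hypothesis, and that hypothesis is necessary.

\begin{table}[ht]
\centering
\caption{Results with a prescribed first coordinate}\label{tab}
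\vspace{.2cm}
\begin{tabular}{l|ll}
\hline
Source & Weight $\psi(q)$ & Hypothesis on $\alpha$\\
\hline
\citet{BM} & $\log^2q$ & $\Bad$\\
\citet{Badziahin} & $\log q\log\log q$ & $\Bad$\\
\citet{FK} & $\log q\log\log q$ & $\Bad(\log\log)$\\
Theorem~\ref{thm:main} & $\log q$ & $\Bad(\log)$\\
\hline
\end{tabular}
\end{table}

We note four consequences. First, the projection of $\Mad(\log)$ onto a coordinate axis is exactly $\Bad(\log)$. This set contains $e$, whose $k$th partial quotient is $O(k)$. For $\lambda>1$, Theorem~\ref{thm:main} applies to almost every $\alpha$ with the weight $\log^\lambda q$.

Second, there is a set of $\beta$ of dimension one such that $(\alpha,\beta)\in\Mad(\log)$ for all quadratic irrationals $\alpha$ simultaneously.

Third, there is an uncountable set of badly approximable numbers any two of which form a pair in $\Mad(\log)$. Indeed, Zorn's lemma gives a maximal set with this property, and Theorem~\ref{thm:main} would enlarge it if it were countable.

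Finally, since $\Bad$ has dimension one, the slicing inequality \citep[Corollary~7.12]{Falconer} gives $\dim\Mad(\log)=2$, in agreement with statement [L2] of \citet{BV}. That statement on its own gives no information about any particular $\alpha$.

\section{Final remarks}\label{sec:final}

For admissible weights, every vertical line either misses $\Mad(\psi)$ for a trivial reason or meets it in a set of full dimension. We have not tried to optimize the numerical constants. Our argument says nothing about weights of smaller order than $\log q$, and hence nothing about Littlewood's conjecture itself. We have also not treated the dual inequality for linear forms, which \citet{Badziahin} and \citet{FK} include with their larger weight.

Theorem~\ref{thm:avg} does not use the arithmetic of $\alpha$. Analogues of Theorems~\ref{thm:Y} and~\ref{thm:X} for curved arcs would therefore be the main step towards finding points of $\Mad(\log)$ on a prescribed planar curve.

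\bigskip
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Split the space of $L^2$ functions of mean zero into its $W$-invariant vectors and their orthogonal complement. Both parts are $HW$-invariant. A unitary representation of $\SL_2(\R)\ltimes\R^2$ without $\R^2$-invariant vectors restricts to a tempered representation of $\SL_2(\R)$ \citep[Chapter~V, Theorem~3.3.1]{HT}. So the second part is tempered for $H$. On $X$ the first part is zero, because noncompact closed subgroups of $\SL_3(\R)$ act ergodically \citep{Moore}. On $Y$ it is the mean zero part of $L^2(\SL_2(\R)/\SL_2(\Z))$. This is tempered because the modular surface has no Laplace eigenvalue in $(0,1/4)$ \citep[Chapter~11]{Iwaniec}.

In a tempered representation, the matrix coefficient of two unit eigenvectors of $\mathrm{SO}(2)$ is bounded by the Harish-Chandra function $\Xi(g)$ \citep{CHH}, and $\Xi(g)\ll|g|^{-1/2}$. Expand $f-\int f\,dm=\sum_{k\in\Z}f_{(k)}$ into such eigenvectors. Taking difference quotients along $\mathrm{SO}(2)$ gives $\sum k^2\|f_{(k)}\|_{L^2}^2\le[f]_\fh^2$. By the Cauchy--Schwarz inequality, $\sum\|f_{(k)}\|_{L^2}\ll\sup|f|+[f]_\fh$. Expanding $f'$ in the same way and summing proves the lemma.
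\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:torus}]
Let $P$ be the six-dimensional group of $p\in\SL_3(\R)$ with $p_{21}=p_{23}=0$. Conjugation by $b_\tau$ enlarges no entry of a matrix in its Lie algebra. The map $(p,\sigma,\beta)\mapsto pV(\sigma,\beta)$ is a diffeomorphism onto an open set. In these coordinates, Haar measure is the product of left Haar measure on $P$ and $d\sigma\,d\beta$.

For small $\rho$, take a smooth probability density on $P$ with $C^1$ norm $O(\rho^{-7})$, supported on elements $\exp(Z)$ with $|Z|\le\rho$. Multiply it by a fixed smooth, nonnegative, compactly supported function of $(\sigma,\beta)$ that equals one on $[0,1]^2$. Summing the product over right translates by $\SL_3(\Z)$ gives a function $f'$ on $X$. The support of the product lies in a fixed compact set, so the sum has $O(1)$ nonzero terms at each point. Hence $\int f'\,dm\ll1$ and $\sup f'+[f']_\fh\ll\rho^{-7}$. Unfolding the sum, we obtain
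\[
\int_{[0,1]^2}F(b_\tau V(\sigma,\beta)\Z^3)\,d\sigma\,d\beta\ll\rho[F]_\fg+\int F(b_\tau x)f'(x)\,dm .
\]
Now $b_\tau=b'h_{3\tau/2}$, where $b'=\diag(2^{-\tau/2},2^{\tau/4},2^{\tau/4})$ commutes with $H$. The function $F\circ b'$ has the same integral and the same $\fh$-seminorm as $F$. By Lemma~\ref{lem:mix}, the last integral is
\[
\ll\int F\,dm+2^{-3\tau/8}\rho^{-7}(1+[F]_\fg).
\]
Take $\rho$ to be a small constant times $2^{-3\tau/64}$, and note that $3/64>1/25$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avg}]
Since $|u(s)|\gg1+|s|$, expanding the square and applying Lemma~\ref{lem:mix} gives
\begin{equation}\label{eq:L2}
\Big\|A_Rf'-\int f'\,dm\Big\|_{L^2}\ll R^{-1/4}(1+[f']_\fh)
\end{equation}
for all $f':M\to[0,1]$ and $R\ge1$.

Let $R_0$ be the least power of two that is at least $\mu^{-5}$. By the choice of $\mu_0$, we may assume that $R_0$ exceeds any given absolute constant. Put $R_{j+1}=R_j^{1200}$, let $J$ be the largest index with $R_J\le T$, and write $R_j=2^{L_j}$ for $j\le J$. Define functions with values in $[0,1]$ by
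\[
f_0=f,\qquad f_{j+1}=\Big|A_{R_j}f_j-\int f_j\,dm\Big|\quad(0\le j\le J).
\]
We take $R=R_J$ and $F=f_{J+1}$.

We have $u(s)\exp(Z)=\exp\{u(s)Zu(-s)\}u(s)$ and $|u(s)Zu(-s)|\le(1+|s|)^2|Z|$. Thus $[f_{j+1}]_\fs\le(1+R_j)^2[f_j]_\fs$ when $\fs$ is normalized by all $u(s)$, and $[f_{j+1}]_\fs\le[f_j]_\fs$ when it is centralized. Since $\prod_{j\le J}(1+R_j)^2\le R^3$, this proves (b). It also gives, by induction,
\begin{equation}\label{eq:lip}
1+[f_j]_\fh\le R_j^{1/400},
\end{equation}
because $9\le R_0^{1/400}$ and $(1+R_j)^2R_j^{1/400}\le R_j^3=R_{j+1}^{1/400}$. Combining \eqref{eq:L2} and \eqref{eq:lip}, we get
\begin{equation}\label{eq:mass}
\int f_{j+1}\,dm\le R_j^{-1/5}\qquad(0\le j\le J),
\end{equation}
which includes (a).

For (c), note that
\[
A_Rf_J(h_Ly)=\frac12\int_{-1}^1f_J(h_Lu(s)y)\,ds .
\]
We use the wavefront argument of \citet{EM}. For small $Z\in\fh$ and $|s|\le1$, Gaussian elimination gives $u(s)\exp(Z)=\exp(Z')u(s')$. Here $Z'\in\fh$ is lower triangular, $s'$ is a smooth function of $s$, and
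\[
|Z'|+|s'-s|+|ds'/ds-1|\ll|Z|.
\]
Since $Z'$ is lower triangular, $|h_LZ'h_L^{-1}|\ll|Z|$. After the change of variable $s\mapsto s'$, we see that replacing $y$ by $\exp(Z)y$ changes the integral by $O\{|Z|(1+[f_J]_\fh)\}$. The same bound follows for arbitrary $Z$ by subdivision. Now (c) follows from \eqref{eq:lip}.

For (d), let $j\le J$ and let $I$ be a dyadic interval of length $R_j2^{-n}$. For each $\beta\in I$, the interval of radius $R_j2^{-n}$ about $\beta$ contains $I$. So \eqref{eq:equiv} gives
\[
\frac1{|I|}\int_If_j(x(\beta'))\,d\beta'\le2A_{R_j}f_j(x(\beta))\le2\int f_j\,dm+2f_{j+1}(x(\beta)).
\]
The set $S_{n-L_j}$ is a union of such intervals. Integrating over it, we obtain
\[
\int f_j\circ x\,d\nu_{n-L_j}\le2\int f_j\,dm+2\int f_{j+1}\circ x\,d\nu_{n-L_j}.
\]
Put $L_{J+1}=\ell\ge L_J$ and $t_j=2^{\theta L_j}\int f_j\circ x\,d\nu_{n-L_j}$ for $0\le j\le J+1$. By \eqref{eq:sieve},
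\[
\int f\circ x\,d\nu_{n-1}\le t_0,\qquad t_j\le2R_j^\theta\int f_j\,dm+2t_{j+1}.
\]
Iterating and using \eqref{eq:mass}, we find
\[
t_0\le2R_0^\theta\mu+\sum_{j=1}^J2^{j+1}R_{j-1}^{1200\theta-1/5}+2^{J+1}t_{J+1}.
\]
The first term is $\ll\mu^{1/2}$, and the sum is $\ll R_0^{-1/10}\le\mu^{1/2}$. Finally $2^J\le L_J\le n$, and $t_{J+1}$ is at most $2^{\theta\ell}$ times the maximum in (d).
\end{proof}

The next two proofs use a counting bound. For $1\le Q\le2^{3n}$, $r>0$ and $t\in\R$,
\begin{equation}\label{eq:count}
\#\{(k,l)\in\Z^2:\ |k|\le Q,\ |k\alpha+l-t|\le r\}\ll1+\Psi Qr .
\end{equation}
Indeed, by \eqref{eq:alpha} the numbers $k\alpha+l$ are at least $a/\{2Q\psi(2Q)\}$ apart, and $\psi(2Q)\le\psi(2^{4n})\le D^2\Psi$.

\begin{proof}[Proof of Theorem~\ref{thm:Y}]
Put $Q=2^{N/2}$ and $\mathcal O=\{\exp(Z):Z\in\fh,\ |Z|\le\rho\}$. Choose independently $\beta$ uniform in $[0,1]$, $o$ Haar uniform in $\mathcal O$, and a row vector $z$ uniform in the disc of radius $1/Q$. Set
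\[
g=o\,h_Nu(\beta),\qquad\xi=(0,\alpha)+zg,\qquad y=[g,\xi].
\]
The lattice $y$ arises from $y_N(\beta)$ by applying $o$ and then the element of $W$ with parameter $z$. Hence
\[
|F(y)-F(y_N(\beta))|\le\rho[F]_\fh+[F]_\fw/Q .
\]
If $g\Z^2$ has a nonzero vector shorter than $\rho$, then $\|q\beta\|\le2\rho/Q$ for some $1\le q\le2\rho Q$. This has probability at most $8\rho^2$. It therefore suffices to show that the law of $y$ has density $\ll\Psi^2\rho^{-7}$, relative to $m$, at points $[g_0,\xi_0]$ for which $g_0\Z^2$ has no such vector. By Gauss reduction, we may assume $|g_0|\ll1/\rho$.

We first bound the density of the pair $(g,\xi)$. If $o\,h_Nu(\beta)=o'h_Nu(\beta')$ with $o,o'\in\mathcal O$ and $\beta,\beta'\in\R$, then $u(Q^2(\beta-\beta'))\in\mathcal O^{-1}\mathcal O$, and so
\begin{equation}\label{eq:close}
|\beta-\beta'|\ll Q^{-2}.
\end{equation}
As $\mathcal O$ has Haar measure $\gg\rho^3$, the density of $g$ is $\ll\rho^{-3}Q^{-2}$. Given $g$, the density of $\xi$ is at most $Q^2$. Thus $(g,\xi)$ has density $\ll\rho^{-3}$.

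It remains to count the representatives $(g_0\gamma,(\xi_0+l)\gamma)$ in the support of $(g,\xi)$. For such a representative, let $k$ be the bottom row of $\gamma^{-1}$. From $\gamma^{-1}=u(-\beta)h_N^{-1}o^{-1}g_0$ and $(\xi_0+l)\gamma=(0,\alpha)+zg_0\gamma$, we get
\[
k=(0,Q)\,o^{-1}g_0,\qquad\xi_0+l-\alpha k=zg_0 .
\]
Hence $|k|\ll Q/\rho$ and $|\xi_0+l-\alpha k|\ll1/(Q\rho)$. Applying \eqref{eq:count} to each of the two coordinates leaves $O(\Psi^2\rho^{-4})$ possibilities for $(k,l)$. The row $k$ determines $\gamma$ up to right multiplication by $u(j)$ with $j\in\Z$. This replaces $\beta$ by $\beta+j$, so \eqref{eq:close} allows only $O(1)$ values of $j$. The density of $y$ is therefore $\ll\rho^{-3}\cdot\Psi^2\rho^{-4}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:X}]
Put $d=\diag(2^{n-2\tau},2^\tau,2^{\tau-n})$ and $U=I_3+\alpha E_{13}$. The function
\[
F^*(\sigma,\beta)=F(dUV(\sigma,\beta)\Z^3)
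\]
is $\Z^2$-periodic. A matrix multiplication shows that
\[
\exp(2^{3\tau-n}\sigma E_{21})\,x_\tau(\beta)=dUV(\sigma,\beta+\sigma\alpha)\Z^3 .
\]
With $K=\rho2^{n-3\tau}$, it follows that
\begin{equation}\label{eq:thick}
\frac1{|I|}\int_IF(x_\tau(\beta))\,d\beta\le\rho[F]_\fe+\frac1{K|I|}\int_0^K\!\!\int_IF^*(\sigma,\beta+\sigma\alpha)\,d\beta\,d\sigma .
\end{equation}

Consider the map $(\sigma,\beta)\mapsto(\sigma,\beta+\sigma\alpha)$ from $[0,K]\times I$ to $\R^2/\Z^2$. Its Jacobian is one. Two preimages of a point differ by $(k,-k\alpha-l)$ with integers $k,l$ satisfying $|k|\le K$ and $|k\alpha+l|\le|I|$. By \eqref{eq:count}, each point has $\ll1+\Psi(1+K)|I|$ preimages. Moreover,
\[
K\ge K|I|=\rho2^{\ell-3\tau}\ge\rho2^{-9\eta\tau},
\]
because $3\tau>n$ implies $3\tau-n\le3\eta n\le9\eta\tau$. So the last term of \eqref{eq:thick} is
\[
\ll\Psi\rho^{-1}2^{9\eta\tau}\int_{[0,1]^2}F^* .
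\]

To bound this integral, write $dU=b_\tau g$ with $g=\diag(2^s,1,2^{-s})U$ and $s=n-3\tau/2\in[0,n]$. The matrix $g$ lies in the copy of $\SL_2(\R)$ acting on the first and third coordinates, which commutes with $b_\tau$. The corresponding planar lattice consists of the vectors $(2^s(q\alpha+p),2^{-s}q)$. A nonzero one has length at least one if $q=0$ or $|q|\ge2^n$. Otherwise the product of its coordinates has absolute value at least $a/\Psi$. All nonzero vectors thus have length $\gg\Psi^{-1/2}$.

Gauss reduction now gives $g=g_1\gamma$ in this copy of $\SL_2(\R)$, with $\gamma$ integral and $|g_1|=|g_1^{-1}|\ll\Psi^{1/2}$. Conjugation by $\gamma$ acts on the matrices $V(\sigma,\beta)$ by a measure preserving automorphism of $\R^2/\Z^2$. Hence
\[
\int_{[0,1]^2}F^*=\int_{[0,1]^2}F(g_1b_\tau V(\sigma,\beta)\Z^3)\,d\sigma\,d\beta .
\]
Since $[F\circ g_1]_\fg\ll\Psi[F]_\fg$, Lemma~\ref{lem:torus} applied to $F\circ g_1$ completes the proof.
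\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
We show that, for each sufficiently small fixed $c$,
\begin{equation}\label{eq:goal}
\nu_{n-1}(B_n)\ll c^{1/2}+o(1)\qquad(n\to\infty),
\end{equation}
uniformly over $\theta$-sieves. The implied constant does not depend on $c$, so this suffices. We assume that $n$ is large in terms of $c$. Note that $n\le\Psi\le1/\eps\le n^{O(1)}$.

If $q\in\mathcal Q_n$, then $q/\psi(q)\le c2^n/(a\Psi)$ by \eqref{eq:alpha}. Since $\psi(q)$ grows at most like a power of $\log q$, this gives $q\le2^{2n}$. Then $\psi(q)\le D\Psi$, and so $q\le2^n$ provided $c\le a/D$. Put
\[
\tau_0=\lceil\eta^{-1}\log\Psi\rceil,\qquad\chi(t)=\min\{1,\max(0,2-t)\}.
\]
The function $t\mapsto\chi(e^t)$ is $2$-Lipschitz. We bound the contributions to $B_n$ of three ranges of $q$.

\medskip\noindent\emph{Large denominators: $q>2^{n-\tau_0}$.}
For an integer $0\le t<\tau_0$, let $N_t$ be the number of $q\in\mathcal Q_n$ with $2^{n-t-1}<q\le2^{n-t}$. Each such $q$ gives a point $(q,w)$, with $|w|=\|q\alpha\|$, of the unimodular lattice $\{(q,q\alpha+p):p,q\in\Z\}$. These points lie in the rectangle
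\[
|q|\le2^{n-t},\qquad|w|\le4\eps2^{2t-n},
\]
which has area $16\eps2^t$. If they span the plane, Pick's formula for the convex hull of these points and the origin gives $N_t\ll\eps2^t$. Otherwise they are positive integer multiples $j(q_0,w_0)$ of one lattice point. Since $q_0|w_0|\ge a/\Psi$, we then have $j^2\le4c2^t/a$. In either case,
\[
N_t\ll\eps2^t+(c2^t)^{1/2}.
\]

For each such $q$, the set $\{\beta:\|q\beta\|\le2q2^{-n}\}$ has period $1/q<2^{t+1-n}$ and density at most $2^{2-t}$. It occupies a proportion at most $2^{3-t}$ of any interval of length $2^{t+1-n}$. By \eqref{eq:sieve}, its $\nu_{n-1}$-measure is at most $2^{3-(1-\theta)t}$. As $2^{\theta\tau_0}\le2\Psi^\eta$, this range contributes
\[
\ll\sum_{t<\tau_0}\big(\eps2^{\theta t}+c^{1/2}2^{-(1/2-\theta)t}\big)\ll\tau_0\Psi^{\eta-1}+c^{1/2}=c^{1/2}+o(1).
\]

\medskip\noindent\emph{Small denominators: $q\le2^{(2/3-\eta)n}$.}
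Put $r=2^{(1/6-\eta)n}$, and define on $Y$
\[
f(y)=\sup_{(w,v)\in y,\ v\ne0}\chi\Big(\frac{|w||v|^2}{5\eps}\Big)\chi\Big(\frac{|v|}{3r}\Big).
\]
Suppose $q\in\mathcal Q_n$ is in this range and $\|q\beta\|\le2q2^{-n}$. Then $y_n(\beta)$ contains a vector with $|w|=\|q\alpha\|$ and $v=(\pm2^{n/2}\|q\beta\|,2^{-n/2}q)$. It satisfies $|v|^2\le5q^22^{-n}\le5r^2$ and $|w||v|^2\le5\eps$. Hence $f(y_n(\beta))=1$.

For $Z\in\fh$, the map $\exp(Z)$ fixes $w$ and changes $\ln|v|$ by at most $|Z|$, so $[f]_\fh\le6$. An element of $W$ fixes $v$ and changes $w$ by $zv$, so $[f]_\fw\ll r^3/\eps$. For $k\ne0$, the number $\xi k$ is uniform modulo one when $\xi$ is uniform modulo $\Z^2$. Siegel's formula in the plane therefore gives
\[
\int f\,dm\le\int_{|v|\le6r}\min(1,20\eps|v|^{-2})\,dv\ll\eps\log(r^2/\eps)\ll\eps n\le c .
\]

Apply Theorem~\ref{thm:avg} to $x=y_n$, with $\mu$ a constant multiple of $c$, $T=2^{\eta n/2}$ and $\ell=n$. Let $R=2^L$ and $F$ be as it provides, and put $\tilde F=F\circ h_L$. Then $F(y_n(\beta))=\tilde F(y_{n-L}(\beta))$. Conjugation by $h_L$ has norm $R^{1/2}$ on $\fw$, so
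\[
\int\tilde F\,dm\le R^{-1/5},\qquad[\tilde F]_\fh\ll R^{1/400},\qquad[\tilde F]_\fw\ll R^{7/2}r^3/\eps .
\]
Theorem~\ref{thm:Y}, with $N=n-L$ and $\rho=R^{-1/50}$, yields
\[
\int_0^1F(y_n(\beta))\,d\beta\ll R^{1/400-1/50}+R^42^{-3\eta n}/\eps+\Psi^2R^{7/50-1/5}\ll\eps^{-2}R^{-1/60},
\]
where we used $2^{-3\eta n}\le R^{-6}$. Now $R^{-1/60}\le2^{-\eta n/144000}$ and $\theta\le10^{-8}\eta$. So the second term in Theorem~\ref{thm:avg}(d) tends to zero, and this range contributes $\ll c^{1/2}+o(1)$.

\medskip\noindent\emph{Intermediate denominators.}
Put $\tau_{i+1}=\tau_i+\lceil\eta\tau_i\rceil$. The remaining $q$ are covered by the blocks $2^{n-\tau_{i+1}}<q\le2^{n-\tau_i}$ with $\tau_i\le(1/3+\eta)n$. Fix one block, write $\tau=\tau_i$ and $\Delta=\lceil\eta\tau\rceil$, and define
\[
\varphi(w,v)=\chi\Big(\frac{|w||v|^2}{5\eps}\Big)\chi\Big(\frac{|v|}3\Big)\chi\Big(\frac{2^{-\Delta}}{|v|}\Big),\qquad f(x)=\sup_{(w,v)\in x}\varphi(w,v)\quad(x\in X),
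\]
with $\varphi=0$ when $v=0$. Suppose $q\in\mathcal Q_n$ is in the block and $\|q\beta\|\le2q2^{-n}$. Put $s=2^{\tau-n}q\in(2^{-\Delta},1]$. The lattice $x_\tau(\beta)$ contains a vector with $|w|=2^{n-2\tau}\|q\alpha\|\le\eps/s^2$ and $v=(\pm2^\tau\|q\beta\|,s)$. Since $s\le|v|\le\sqrt5\,s$, we have $f(x_\tau(\beta))=1$.

As before, $[f]_\fh\le8$. The function $\varphi$ has Lipschitz constant $O(2^\Delta/\eps)$ and is supported in a ball of radius $O(2^{2\Delta})$ about the origin. Hence
\[
[f]_\fg\ll\Lambda:=2^{3\eta\tau}/\eps .
\]
Siegel's formula in $\R^3$ gives $\int f\,dm\le\int\varphi\ll\eps\Delta\le c\tau/n$.

Apply Theorem~\ref{thm:avg} to $x=x_\tau$, with $\mu$ a constant multiple of $c\tau/n$, $T=2^{\tau/100}$ and $\ell=\min(n,3\tau)$. The condition $T\ge2\mu^{-5}$ holds because $2^{\eta\tau}\ge\Psi\ge n$. The resulting $R$ and $F$ satisfy $[F]_\fe\ll\Lambda$, $[F]_\fg\ll R^3\Lambda$ and $2^{-\tau/25}\le R^{-4}$. Theorem~\ref{thm:X} with $\rho=R^{-1/10}$ gives, for $|I|=2^{\ell-n}$,
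\begin{align*}
\frac1{|I|}\int_IF(x_\tau(\beta))\,d\beta&\ll\Lambda R^{-1/10}+\Psi2^{9\eta\tau}R^{1/10}\big(R^{-1/5}+\Psi\Lambda R^{-1}\big)\\
&\ll\eps^{-3}2^{12\eta\tau}R^{-1/10}.
\end{align*}
Here $R^{-1/10}\le2^{-\tau/1200000}\le2^{-83\eta\tau}$, and $2^{\theta\ell}\le2^{\eta\tau}$. By Theorem~\ref{thm:avg}(d), the block contributes
\[
\ll(c\tau/n)^{1/2}+n\eps^{-3}2^{-70\eta\tau}\le(c\tau/n)^{1/2}+c^{-3}\Psi^{-66}.
\]
There are at most $n$ blocks, and $\tau_{i+1}\ge(1+\eta)\tau_i$. So the first terms sum to $O(c^{1/2})$ and the second terms to $o(1)$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The last assertion follows from $\|q\beta\|\le1/2$. For the first, write $\mathcal A=\{\alpha_1,\alpha_2,\dots\}$ and put $\kappa=1-2^{-\theta}$. For $i\ge1$, apply Theorem~\ref{thm:step} to $\alpha_i$ with $\delta=2^{-i}\kappa/3$. Denote the resulting constants and sets by $c_i$, $n_i$, $\mathcal Q_n^i$ and $B_n^i$.

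To make $\beta$ badly approximable, choose an integer $n_0\ge3$ with $12\cdot2^{-(1-\theta)n_0}\le\kappa/3$. For $n\ge n_0$, let $\mathcal Q_n^0=\{q\ge1:q^2\le2^{n-n_0}\}$, and define $B_n^0$ from $\mathcal Q_n^0$ as before. Distinct fractions with denominators in $\mathcal Q_n^0$ are at least $2^{n_0-n}$ apart. An interval of that length therefore meets at most three of the intervals of length $2^{2-n}$ that make up $B_n^0$. By \eqref{eq:sieve}, $\nu_{n-1}(B_n^0)\le\kappa/3$ for every $\theta$-sieve.

Let $\mathcal Z$ be the set of $\beta\in[0,1]$ such that
\begin{equation}\label{eq:Z}
\|q\beta\|>q2^{-n}\qquad\text{for all }i\ge0,\ n\ge n_i\text{ and }q\in\mathcal Q_n^i .
\end{equation}
We check that $\mathcal Z$ is contained in the set in the theorem. Fix $\beta\in\mathcal Z$ and $i$. For each $q$, let $n\ge n_i$ be least with $q\in\mathcal Q_n^i$. Since the sets $\mathcal Q_n^i$ are finite, $n\to\infty$ as $q\to\infty$. In particular, $q\notin\mathcal Q_{n-1}^i$ for large $q$. If $i=0$, this gives $q\|q\beta\|>q^22^{-n}>2^{-n_0-1}$, so $\beta\in\Bad$. If $i\ge1$, it gives $q^2\|q\alpha_i\|>c_i2^{n-1}/\psi(2^n)$. Hence $2^n\le q^4$ for large $q$, and
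\[
q\|q\alpha_i\|\|q\beta\|>q^2\|q\alpha_i\|2^{-n}>\frac{c_i}{2\psi(q^4)}\ge\frac{c_i}{2D^2\psi(q)} .
\]

We claim that $\dim\mathcal Z\ge1-\theta$. If not, $\mathcal Z$ is covered by a family $\mathcal C$ of dyadic intervals with $\sum_{I\in\mathcal C}|I|^{1-\theta}\le\kappa/9$. Every member of $\mathcal C$ has length less than one. Start with $S_0=[0,1]$, and suppose that $S_0,\dots,S_{n-1}$ is a $\theta$-sieve. Divide $S_{n-1}$ into dyadic intervals of length $2^{-n}$, and discard those of the following two kinds.

First, discard the intervals containing a point that violates \eqref{eq:Z} for this value of $n$. They lie in the union of the $B_n^i$ with $n_i\le n$, so their total length is at most $(2\kappa/3)|S_{n-1}|$. Second, discard the intervals that meet a member of $\mathcal C$ of length $2^{-n}$. There are at most $(\kappa/9)2^{(1-\theta)n}$ such members, and each meets at most three intervals. The total length of this kind is thus at most $(\kappa/3)2^{-\theta n}\le(\kappa/3)|S_{n-1}|$.

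The union $S_n$ of the remaining intervals satisfies $|S_n|\ge(1-\kappa)|S_{n-1}|=2^{-\theta}|S_{n-1}|$, so the construction continues indefinitely. The nested nonempty compact sets $S_n$ have a common point. It belongs to $\mathcal Z$ but to no member of $\mathcal C$, a contradiction. This proves the claim, and letting $\theta\to0$ proves the theorem.
\end{proof}

\end{document}
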